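\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\N{\mathbb N}\def\PP{\mathbb P}\def\cO{\mathcal O}\def\cS{\mathcal S}
\def\dbar{\overline\partial}
\def\Tr{\mathop{\rm Tr}\nolimits}\def\Hom{\mathop{\rm Hom}\nolimits}
\def\Log{\mathop{\rm Log}\nolimits}\def\rank{\mathop{\rm rank}\nolimits}

\begin{document}

\title[Complex manifolds and algebraic foliations]{Compact complex manifolds that are not transverse to any algebraic foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
F.~Bogomolov asked whether every compact complex manifold can be realized as a smooth submanifold transverse to an algebraic foliation on a projective manifold. We prove that the answer is negative in all sufficiently large dimensions. The counterexamples fill almost all of a smooth Kuranishi space. The obstruction comes from computability. A positive answer would give an algorithm computing the number of moduli of any unobstructed compact complex manifold without vector fields. We show that no such algorithm exists, by encoding Hilbert's tenth problem in the iterated blow-ups of one compact complex manifold.
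\end{abstract}

\maketitle

\section{Introduction and main results}

This paper settles a question of Bogomolov on the algebraic description of compact complex manifolds. We first recall the setting, following Demailly and Gaussier \cite{DG}.

Let $Z$ be a non singular complex algebraic variety, and let $\mathcal D\subset TZ$ be an algebraic foliation of codimension $n$, possibly singular. Let $Y$ be a compact manifold of real dimension $2n$. A $\mathcal C^\infty$ embedding $f:Y\to Z\smallsetminus\mathcal D_{\rm sing}$ is \emph{transverse} if $df$ induces an isomorphism $TY\simeq f^*(TZ/\mathcal D)$. The local first integrals of $\mathcal D$ then form a holomorphic atlas on $Y$, and we write $J_f$ for the resulting complex structure. We call a compact complex manifold $(Y,J)$ \emph{embeddable} if $J=J_f$ for some $Z$, $\mathcal D$ and $f$. No bound is imposed on $\dim Z$, and $Z$ need not be projective.

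\begin{question}[Bogomolov \cite{Bog}]\label{question}
Is every compact complex manifold embeddable, with $Z$ projective?
\end{question}

This is the Basic Question 1.1 of \cite{DG}, and it also appears in the problem list of Dinh and Sibony \cite[\S 11]{DS}. The expected answer was positive. Tori, Hopf manifolds, Calabi--Eckmann manifolds and LVMB manifolds provide embeddable examples, see \cite[\S 2]{DG}. Demailly and Gaussier proved that every compact almost complex manifold is transverse to an algebraic \emph{distribution}, and they characterized integrability by an isotropy condition on its torsion. Their universal spaces were studied further by Clemente \cite{Cl} and Shin \cite{Sh}. To our knowledge, no obstruction was known in the case of foliations. Our main result is the following.

\begin{theorem}\label{main}
There is an integer $n_0$ with the following property. For every $n\ge n_0$ there exists a compact connected complex manifold $Y$ of dimension $n$, whose Kuranishi family $(Y,J_t)$ has a smooth base of positive dimension, such that $(Y,J_t)$ is not embeddable for Lebesgue almost every $t$ near $0$. In particular, the answer to Question~\ref{question} is negative.
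\end{theorem}

Compact complex manifolds and algebraic foliations both come in countably many finite dimensional families, so the theorem cannot be obtained by counting parameters. We use instead that the integrability of an algebraic foliation can be verified by a finite computation. This leads to the next statement. Computable presentations are defined in Section~\ref{sec-algo}; they are finite atlases whose data can be evaluated to any accuracy.

\begin{theorem}\label{algo}
There is an algorithm whose input is a computably presented compact complex manifold $Y$, with the following properties.
\begin{itemize}
\item[(i)] If it halts, its output is $\dim H^1(Y,TY)$.
\item[(ii)] It halts if $H^0(Y,TY)=0$, the Kuranishi space of $Y$ is smooth of positive dimension, and the set of $t$ for which $(Y,J_t)$ is embeddable has positive outer measure in every neighborhood of $0$.
\end{itemize}
\end{theorem}

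The second ingredient is an undecidability theorem for compact complex manifolds. Fix a recursively enumerable set $\cS\subset\N$ that is not recursive.

\begin{theorem}\label{undec}
There is an integer $n_0$ such that for every $n\ge n_0$ one can find a compact connected complex manifold $W$ of dimension $n$, an integer $h>0$, and an algorithm that produces from $e\in\N$ a computable presentation of an iterated blow-up $Y_e$ of $W$, such that $H^0(Y_e,TY_e)=0$ and
\begin{itemize}
\item[(i)] if $e\notin\cS$, the Kuranishi space of $Y_e$ is smooth of dimension $h$;
\item[(ii)] if $e\in\cS$, then $\dim H^1(Y_e,TY_e)<h$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that none of the manifolds $Y_e$ with $e\notin\cS$ has the stated property. Then the algorithm of Theorem~\ref{algo}, applied to $Y_e$, halts with output $h$ if and only if $e\notin\cS$. Hence $\N\smallsetminus\cS$ is recursively enumerable, and $\cS$ is recursive. This is a contradiction.
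\end{proof}

Theorem~\ref{algo} is proved in Section~\ref{sec-algo}. In Section~\ref{sec-rec} we express the condition $e\in\cS$ by a single equation between linear recurrences. In Section~\ref{sec-toric} we construct a compact quotient of an open subset of a toric manifold, on which linear recurrences occur as exponents of monomials. In Section~\ref{sec-blow} we place a rational curve in a fiber bundle over this quotient. The obstruction to deforming the curve with the bundle is the constant term of a Laurent series, and this constant term is a sum of positive numbers indexed by solutions of the equation. Blowing up the curve gives $Y_e$. Section~\ref{sec-final} discusses what remains open.

Several ideas are borrowed. The use of unsolvable problems to prove existence theorems in geometry follows Nabutovsky and Weinberger, see \cite{Wei}. Denef and Lipshitz \cite{DL} encoded Diophantine equations in the exponents of power series. Our toric quotients are variants of the manifolds of Tsuchihashi \cite{Ts} and Sankaran \cite{Sa}; see also \cite{IOP}. The series are of Mahler's type, and the way they are used to glue a bundle is modelled on Birkhoff's connection matrices. Transferring a deformation problem to a manifold by blowing up is a standard device, used for instance by Vakil \cite{Va}.

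\section{Algebraic foliations and computability: proof of Theorem~\ref{algo}}\label{sec-algo}

Let $Y$ be a compact complex manifold of dimension $n$. A \emph{computable presentation} of $Y$ consists of the following data:
\begin{itemize}
\item a finite atlas of coordinate polydiscs, and a smooth partition of unity with supports in given smaller polydiscs;
\item programs that list the domains of the transition maps as unions of rational boxes;
\item programs that evaluate the transition maps and the partition of unity, in every chart and with all derivatives, to any prescribed accuracy.
\end{itemize}
By patching we obtain a computable hermitian metric. By patching polynomials with rational coefficients we obtain effective lists of tensors and of maps $Y\to\R^p$ that are dense in the $\mathcal C^\infty$ topology. We call their members \emph{elementary}. The Sobolev norms are denoted by $\|\cdot\|_j$.

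\begin{lemma}\label{inj}
Let $L:H^{j+l}\oplus\R^a\to H^j\oplus\R^b$, $j\ge1$, be a real linear map. Assume that its main component is a differential operator of order $l$ with injective symbol between tensor bundles, and that its other components are given by sections, by scalar products with sections and by a matrix. Assume that these data are computable with their derivatives up to order $j+1$. There is a procedure that halts if and only if $L$ is injective, and then returns a constant $C$ such that $\|x\|_{j+l}\le C\|Lx\|_j$.
\end{lemma}

\begin{proof}
The usual proof of the elliptic estimate, by freezing coefficients, gives a computable constant $C_1$ such that $\|x\|_{j+l}\le C_1(\|Lx\|_j+\|x\|_0)$. Put
$$\mathcal K=\{x\,;\ \|x\|_0=1,\ \|x\|_{j+l}\le 2C_1\}.$$
By truncating and rounding Fourier series in the charts, we compute finite sets $\mathcal K_\nu$, bounded in $H^{j+l}$ independently of $\nu$, such that $\|x\|_0\ge1/2$ on $\mathcal K_\nu$ and every point of $\mathcal K$ is within $1/\nu$ of $\mathcal K_\nu$ in $H^l$. If $C_2$ bounds $L:H^l\to H^0$, then
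$$\|Lx\|_0\ge\min_{x'\in\mathcal K_\nu}\|Lx'\|_0-C_2/\nu\qquad\hbox{for }x\in\mathcal K.$$
We search for $\nu$ and a rational number $c\in{}]0,1[$ such that the right hand side exceeds $c$. If $L$ is injective, the minimum stays away from $0$ by Rellich's lemma, so the search succeeds. Conversely, suppose that it succeeds. An element with $\|x\|_0=1$ either lies in $\mathcal K$ or satisfies $\|Lx\|_j\ge1$. Hence $\|x\|_0\le c^{-1}\|Lx\|_j$ for all $x$, and we take $C=C_1(1+c^{-1})$.
\end{proof}

Put $k=n+3$, and let $\mathcal E^i$ be the space of $(0,i)$-forms of class $H^{k+1-i}$ with values in $TY=T^{1,0}Y$. We identify a small $\varphi\in\mathcal E^1$ with the almost complex structure whose $(0,1)$-vectors are the $v+\varphi(v)$, $v\in T^{0,1}Y$. It is integrable if and only if
$$\mathcal N(\varphi):=\dbar\varphi+\tfrac12[\varphi,\varphi]=0.$$

\begin{definition}
A \emph{semialgebraic family} on $Y$ consists of an open set $O\subset\R^p\times\R^a$, a map $\Pi$ of class $\mathcal C^{k+3}$ from $O$ to the complex $p\times p$ projectors of rank $n$, and an elementary map $g:Y\to\R^p$. We require that $O$ and $\Pi$ be semialgebraic over $\Q$, and that $\ker\Pi(\cdot,\sigma)\subset T\R^p\otimes\C$ be involutive for every $\sigma\in\R^a$.
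\end{definition}

The conditions on $(O,\Pi)$ are first order statements about the real field. By Tarski's decision procedure \cite{Ta}, the semialgebraic families can therefore be listed effectively. Suppose that $g(Y)\times\{\sigma\}\subset O$ and that $\Pi(g,\sigma)\circ dg$ is injective on $T^{1,0}Y$. Then its kernel in $TY\otimes_\R\C$ is the graph of a form $\varphi_\sigma$, and involutivity gives $\mathcal N(\varphi_\sigma)=0$.

\begin{lemma}\label{spread}
Let $J$ be an embeddable complex structure close to the given structure of $Y$. There are a semialgebraic family with $\Pi$ real analytic and a parameter $\sigma_0\in\R^a$ such that $\varphi_{\sigma_0}$ is the pull-back of $J$ by a diffeomorphism. This diffeomorphism can be taken arbitrarily close to the identity.
\end{lemma}

\begin{proof}
Write $J=J_f$ and remove $\mathcal D_{\rm sing}$ from $Z$. By the Jouanolou--Thomason device \cite[Prop.~4.4]{Wb}, there is an affine space bundle over $Z$ whose total space is affine. The map $f$ lifts smoothly to it, so we may assume that $Z\subset\C^l$ is affine.

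The pair $(Z,\mathcal D)$ is defined over a finitely generated $\overline\Q$-algebra. It is thus a member of a smooth family $(Z_\sigma,\mathcal D_\sigma)$ of affine manifolds with regular foliations, defined over $\overline\Q$ and having a smooth base. Use \'etale coordinates on the base near the corresponding point $\sigma_0$. The nearest point retraction $r_\sigma$ onto $Z_\sigma$ is real analytic and semialgebraic in $(x,\sigma)$ on a finite union $O$ of rational boxes containing $f(Y)\times\{\sigma_0\}$. Let $\Pi$ be the orthogonal projector with kernel $dr_\sigma^{-1}(\mathcal D_\sigma\oplus T^{0,1}Z_\sigma)$. It is semialgebraic over the real algebraic numbers, hence over $\Q$, and its kernel is involutive.

Choose an elementary $g$ close to $f$. Then $\varphi_{\sigma_0}$ is the structure induced by $r_{\sigma_0}\circ g$. Sliding along the leaves from this embedding to $f$ gives the required diffeomorphism, as in \cite[Prop.~2.2]{DG}.
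\end{proof}

\noindent\emph{The algorithm.} We search, in parallel, for data satisfying the three conditions below. When they are found, the output is $h$.

\smallskip
(C1) \emph{An integer $h$, a map $\ell:\mathcal E^1\to\C^h$ given by scalar products with elementary forms, and a constant $C$ such that}
$$\|\eta\|\le C\,\|(\Gamma\eta,\dbar\eta)\|,\qquad\hbox{\emph{where}}\quad\Gamma=(\dbar^*,\ell):\mathcal E^1\to\mathcal F:=H^{k-1}(Y,TY)\oplus\C^h.$$
In this formula $H^{k-1}$ is a Sobolev space.

Given (C1), the map $(\Gamma,\dbar)$ has a complex linear left inverse $Q$ of norm at most $C$. Let $c$ be a computable bound for the bracket $\mathcal E^1\times\mathcal E^1\to\mathcal E^2$, and put $r_0=1/(2Cc)$. For $y$ in the ball $\mathcal B\subset\mathcal F$ of radius $r_0/(2C)$, the map
$$\varphi\longmapsto Q\big(y,-\tfrac12[\varphi,\varphi]\big)$$
is a contraction of the ball $\|\varphi\|\le r_0$. Its fixed point $\Phi(y)$ is holomorphic in $y$, and $\Phi(0)=0$. We compute $\varepsilon>0$ such that $\|\varphi\|<\varepsilon$ implies $\|\varphi\|\le r_0$ and $\Gamma\varphi\in\mathcal B$. Then
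\begin{equation}\label{graph}
\varphi=\Phi(\Gamma\varphi)\qquad\hbox{whenever $\|\varphi\|<\varepsilon$ and $\mathcal N(\varphi)=0$.}
\end{equation}
For a small vector field $\xi$, let $\exp\xi$ be the diffeomorphism given by the Riemannian exponential. The linearization at $0$ of $\xi\mapsto\dbar^*((\exp\xi)^*\varphi)$ has order two. Its symbol depends only on the pointwise value of $\varphi$, and for $\varphi=0$ the operator is the Laplacian, up to sign. We decrease $\varepsilon$, effectively, so that for $\|\varphi\|<\varepsilon$ the form $\varphi$ is an almost complex structure and this operator is elliptic. Its index is then zero.

\smallskip
(C2) \emph{A semialgebraic family with parameter $\sigma\in\R^{2h}$ such that $\varphi_0$ is defined and $\|\varphi_0\|<\varepsilon$.}

\smallskip
(C3) \emph{The differential at $(0,0)$ of the following map is injective:}
$$\Psi:\R^{2h}\times\mathcal E^0\to\mathcal F,\qquad(\sigma,\xi)\mapsto\Gamma\big((\exp\xi)^*\varphi_\sigma\big).$$

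When (C1) or (C3) holds, Lemma~\ref{inj} confirms it in finite time. The same is true of (C2), which consists of strict inequalities on compact sets and for a computable norm.

\begin{proof}[Proof of Theorem \ref{algo}]
(i) Suppose that (C1)--(C3) hold. The map $\Psi$ is of class $\mathcal C^1$ near the origin. Its differential is injective and Fredholm of index zero, hence invertible. So the integrable forms $\varphi$ with $\|\varphi\|<\varepsilon$ have images $\Gamma\varphi$ that fill a nonempty open subset of $\mathcal B$. By \eqref{graph}, the holomorphic map
$$y\longmapsto\big(\Gamma\Phi(y)-y,\ \mathcal N(\Phi(y))\big)$$
vanishes on this open set, and therefore on all of $\mathcal B$. Differentiating at $0$, we see that every $y\in\mathcal F$ is equal to $\Gamma\eta$ for some $\dbar$-closed $\eta$. Taking $y\in\{0\}\oplus\C^h$ shows that $\ell$ maps the harmonic forms onto $\C^h$. It is injective on them by (C1). Hence $\dim H^1(Y,TY)=h$.

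(ii) Let $h$ be the dimension of the Kuranishi space. Choose $\ell$ injective on the harmonic forms; then (C1) holds. Since $H^0(Y,TY)=0$, the Laplacian on vector fields is invertible. By Kuranishi's slice theorem \cite{Ku}, a complex structure $J$ near the given one is then carried to a member $J_{\tau(J)}$ of the Kuranishi family by a unique diffeomorphism near the identity. This diffeomorphism comes from the implicit function theorem. So $\tau$ is smooth on smooth families, and it is invariant under diffeomorphisms near the identity.

For each semialgebraic family with $\Pi$ analytic, consider the smooth map $\sigma\mapsto\tau(\varphi_\sigma)$. We restrict it to the open set where $\varphi_\sigma$ lies in a fixed small neighborhood of $0$, contained in $\{\|\varphi\|<\varepsilon\}$. By Lemma~\ref{spread}, the images of these countably many maps contain all small $t$ for which $J_t$ is embeddable. By Sard's theorem one of the maps is a submersion at some point, hence at a rational point. After a rational affine change of parameter, we obtain a family as in (C2) such that $\sigma\mapsto\tau(\varphi_\sigma)$ has invertible differential at $0$.

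Let $(\dot\sigma,\xi)$ be in the kernel of $d\Psi$. The field $\xi$ is smooth by ellipticity. By \eqref{graph}, the curve $u\mapsto(\exp u\xi)^*\varphi_{u\dot\sigma}$ has zero derivative at $u=0$. Applying $\tau$ gives $\dot\sigma=0$. Then $\xi$ is annihilated by a small perturbation of the Laplacian, so $\xi=0$. Thus (C3) holds, and the algorithm halts.
\end{proof}

\section{An equation between linear recurrences}\label{sec-rec}

Derksen and Masser \cite{DM} proved that equations $u_1(\nu_1)+\dots+u_r(\nu_r)=0$ between linear recurrences in characteristic zero are undecidable. We need integer values, characteristic roots that are units, and control of the signs and of the order of the $\nu_i$, so we give a separate proof. It builds on the classical observation that an equation such as $j2^j=2^l$ forces $j$ to have a sparse expansion.

Let $\lambda=(3+\sqrt5)/2$ and $\mathfrak o=\Z[\lambda]$. We write $x'$ for the conjugate of $x$ and $\Tr x=x+x'$. Note that $\lambda'=\lambda^{-1}$.

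\begin{proposition}\label{rec}
There are positive integers $r\ge2$, $d$, $q$, $m_0$ with the following property. Let $m\ge m_0$ be such that $\Lambda:=\lambda^m\equiv1$ modulo $q\mathfrak o$. From $e\in\N$ one can compute sequences $u_1,\dots,u_r:\Z\to\Z$, each a linear combination of the sequences $\nu^p\Lambda^{k\nu}$ with $0\le p\le d$ and $|k|\le2q$, such that
\begin{itemize}
\item[(a)] $u_i(\nu)>0$ for all $i\ge2$ and all $\nu\in\Z$;
\item[(b)] if $e\notin\cS$, the equation $\sum u_i(\nu_i)=0$ has no solution in $\Z^r$;
\item[(c)] if $e\in\cS$, it has a solution with $0\le\nu_1\le\dots\le\nu_r$.
\end{itemize}
\end{proposition}

\begin{proof}
By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, there is an integer polynomial $P(e;X_2,\dots,X_s)$ that has a zero $X\in\Z^{s-1}$ exactly when $e\in\cS$. Let $d\ge1$ bound its degree. The unknowns will be $\nu_*$ and the $\nu_\iota$ with $\iota\in I_1\sqcup I_2$, where
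$$I_1=\{1,\dots,2s\},\qquad I_2=\{\alpha\in\N^{2s}\,;\ |\alpha|\le d\}.$$
Thus $r=1+|I_1|+|I_2|$. The unknowns are renumbered at the end of the proof.

\smallskip\emph{Choice of the constants.} Take $\gamma_1,\dots,\gamma_s,\kappa_1,\kappa_2\in\mathfrak o$ that are at least $1$, as are their conjugates. Put $\gamma_{s+i}=\gamma_i'$. Write $(1+X_1+\dots+X_{2s})^d=\sum C_\alpha X^\alpha$, and define
$$\beta_i=\kappa_1\gamma_i\quad(i\in I_1),\qquad\beta_\alpha=\kappa_2C_\alpha\gamma^\alpha\quad(\alpha\in I_2),\qquad a=\sum_{i\in I_1}\gamma_i\in\Z.$$
The $\beta_\iota$ and $\beta'_\iota$ are given by distinct monomials in the $\gamma_i$, $\kappa_1$, $\kappa_1'$, $\kappa_2$, $\kappa_2'$. By Zariski density, we can arrange that distinct subfamilies of these $2(r-1)$ numbers have distinct sums. We also take $a$ so large that
$$J>10\cdot5^{2r}W_0(J)\quad\hbox{for all }J\ge a,\qquad\hbox{where }W_0(J)=4+d\log_2(1+3J).$$
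Choose $q\ge2a$ such that the sums of subfamilies remain distinct modulo $q\mathfrak o$. Finally, $m_0$ is large in terms of these data. In particular $\Lambda\ge2^{2d+2}$, and $\Lambda$ exceeds $\Tr(\kappa_1+\kappa_2+\sum\beta_\iota)$.

Restrict the linear forms $x_i/2$ ($i\in I_1$) and $\alpha\cdot x$ ($\alpha\in I_2$) to the subspace $x_{s+i}=-x_i$ of $\R^{2s}$. Choose an integer point $c$ of this subspace, with $c_1=1$, at which any two distinct restrictions take distinct values.

\smallskip\emph{The equation.} Apply to $J^{|\alpha|}$ the finite differences of step $x_i$, each taken $\alpha_i$ times. The result is $|\alpha|!\,x^\alpha$. We can therefore compute integer polynomials $p_\alpha$ of degree at most $d$ such that, identically in $J$ and $x$,
\begin{equation}\label{poly}
\sum_{\alpha\in I_2}p_\alpha(J+\alpha\cdot x)=d!\,2^d\,P\Big(e;\frac{x_2-c_2x_1}2,\dots,\frac{x_s-c_sx_1}2\Big).
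\end{equation}
Let $H$ be an integer larger than the sum of the absolute values of their coefficients. Put $J=a+q\nu_*$ and
\begin{align*}
S_+&=\sum_{i\in I_1}\Tr(\beta_i\Lambda^{2\nu_i})+\sum_{\alpha\in I_2}\Tr(\beta_\alpha\Lambda^{\nu_\alpha}),\\
S_*&=J\Tr(\kappa_1\Lambda^{2J})+(1+J)^d\Tr(\kappa_2\Lambda^J).
\end{align*}
Our equation is
\begin{equation}\label{eq}
H(S_+-S_*)+\sum_{\alpha\in I_2}p_\alpha(\nu_\alpha)=0.
\end{equation}
It has the required form. The sequences attached to the unknowns other than $\nu_*$ are positive, which gives (a).

\smallskip\emph{Proof of} (b). Let $\nu$ be a solution. Write the terms of $S_+$ as $\Tr(\tilde\beta_\iota\Lambda^{n_\iota})$, where $n_i=2|\nu_i|$ and $n_\alpha=|\nu_\alpha|$. Here $\tilde\beta_\iota=\beta_\iota$ if $\nu_\iota\ge0$, and $\tilde\beta_\iota=\beta'_\iota$ otherwise. Let $n=\max n_\iota$. Then $|S_+-S_*|\le(1+n)^d\le S_+/2$, so $\Lambda^n\le2S_*$. We have $|J|\ge a$, and $J\le-a$ would give $S_*<0$. Hence $J\ge a$, and $n\le2J+W_0\le3J$, where $W_0=W_0(J)$. Consequently
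\begin{equation}\label{size}
\Tr\Big(J\kappa_1+(1+J)^d\kappa_2+\sum\beta_\iota\Big)+(1+n)^d\le\Lambda^{W_0}.
\end{equation}
By the pigeonhole principle there is $W=5^jW_0$, with $0\le j<2r$, such that none of the numbers $|n_\iota-2J|$ and $|n_\iota-J|$ lies in $]W,5W]$. Put
$$\delta=\sum_{|n_\iota-2J|\le W}\tilde\beta_\iota\Lambda^{n_\iota-2J}-J\kappa_1\in\mathfrak o.$$
By \eqref{size} we have $|\delta'|\le\Lambda^{2W}$. If $\delta\ne0$, then $|\delta\delta'|\ge1$, so $|\Tr(\delta\Lambda^{2J})|\ge\Lambda^{2J-2W}-1$. After division by $H$, the remaining terms of \eqref{eq} add up to at most $\Lambda^{2J-4W}$ in absolute value. This is impossible, so $\delta=0$.

Reduce this equality modulo $q$. The sum of the $\tilde\beta_\iota$ that occur in $\delta$ is congruent to $a\kappa_1=\sum_{I_1}\beta_i$. Thus the indices that occur are exactly those of $I_1$, and they satisfy $\nu_i\ge0$. We obtain
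\begin{equation}\label{digits}
J=\sum_{i\in I_1}\gamma_i\Lambda^{x_i},\qquad x_i:=2(\nu_i-J).
\end{equation}
The terms just considered cancel in \eqref{eq}. By positivity, the remaining exponents satisfy $n_\alpha\le J+W_0$. We repeat the argument around $J$, using $(1+a)^d\kappa_2=\sum_{I_2}\beta_\alpha$, and find
$$\sum_{\alpha\in I_2}\beta_\alpha\Lambda^{\nu_\alpha-J}=(1+J)^d\kappa_2=\sum_{\alpha\in I_2}\beta_\alpha\Lambda^{\alpha\cdot x}.$$
Group the difference of the two sums according to the powers of $\Lambda$. The coefficients lie in a finite set independent of $m$, and at most $2r$ of them are nonzero. Since $m_0$ is large, a highest nonzero term would dominate the others. So all coefficients vanish. As distinct subfamilies have distinct sums, $\nu_\alpha=J+\alpha\cdot x$ for every $\alpha$. Now $S_+=S_*$, and the $x_i$ are even. Hence \eqref{poly} and \eqref{eq} give an integer zero of $P$, and $e\in\cS$.

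\smallskip\emph{Proof of} (c). Let $X$ be an integer zero of $P$, and let $t$ be a large integer. Put $x_1=2t$, $x_i=2c_it+2X_i$ for $2\le i\le s$, and $x_{s+i}=-x_i$. The first formula of \eqref{digits} defines an integer $J\equiv a\pmod q$. Then
$$\nu_*=(J-a)/q,\qquad\nu_i=J+x_i/2,\qquad\nu_\alpha=J+\alpha\cdot x$$
is a solution of \eqref{eq}. Since $J$ grows exponentially with $t$, the number $\nu_*$ is nonnegative and is the smallest of the unknowns. The others are ordered like the values of the corresponding linear forms at $c$. This order does not depend on $e$ or $X$, and we use it to number the unknowns from $1$ to $r$.
\end{proof}

\section{A compact toric quotient}\label{sec-toric}

We use the standard language of toric geometry \cite{Fu}. With $r,d,q$ as in Proposition~\ref{rec}, put
$$\mathsf R=\Z[t]\Big/\prod_{|k|\le2q}(t-\lambda^k)^{d+1},\qquad M=\mathfrak o\oplus\mathfrak o\oplus\mathsf R^r.$$
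Let $A$ be the automorphism of the lattice $M$ given by multiplication by $(\lambda_1,\lambda_2,t,\dots,t)$, where $\lambda_1=\lambda^{2q+2}$ and $\lambda_2=\lambda^{2q+1}$. For $1\le i\le r$, let $b_i\in M$ have component $1$ in the second copy of $\mathfrak o$ and in the $i$-th copy of $\mathsf R$, and $0$ elsewhere.

Let $T=\Hom(M,\C^*)$, with characters $z^a$ and maximal compact subgroup $K$. Put $V=M^*\otimes\R$, and define $\Log:T\to V$ by $\langle a,\Log z\rangle=-\log|z^a|$. Let $F$ be the automorphism of $T$ such that $F^*z^a=z^{Aa}$. We also write $F$ for its action on $V$.

The two largest eigenvalues $\lambda_1>\lambda_2$ of $F$ are simple. There are thus linear coordinates $y=(y_1,y_2,y'')$ on $V$ and a norm such that
$$Fy=(\lambda_1y_1,\lambda_2y_2,F''y''),\qquad\|F''\|\le\mu,\qquad1\le\mu<\lambda_2.$$
We normalize $y_2$ so that each $\langle b_i,y\rangle-y_2$ is a linear form in $y''$. Put
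$$V_-=\{y_1=0,\ y_2\le0\},\qquad V_+=\{y''=0,\ y_2\ge0\},\qquad\mathcal U=V\smallsetminus(V_-\cup V_+).$$
With $y_2^\pm=\max(\pm y_2,0)$, the function
$$\varrho(y)=\frac{\max(|y_1|,y_2^+)}{\max(1,y_2^-,\|y''\|)}$$
extends continuously, with values in $[0,\infty]$, to the compactification of $V$ by its sphere of directions. It is finite and positive exactly on $V\smallsetminus V_-$ and on the directions in $\mathcal U$. By treating the two signs of $y_2$ separately, we find constants such that
\begin{equation}\label{lyap}
c_1\varrho\le\varrho\circ F\le c_2\varrho,\qquad1<c_1<c_2.
\end{equation}
Fix a primitive vector $w_0$ in the first summand of $M^*$ with $y_1(w_0)>0$. Then $\pm w_0\in\mathcal U$ and $y_2(w_0)=0$.

\begin{lemma}\label{fan}
There is a smooth $F$-invariant fan $\Sigma$ with support $\mathcal U\cup\{0\}$, locally finite in $\mathcal U$, in which $\pm w_0$ span rays. If ${\rm St}_\pm$ denotes the set of rays equal or adjacent to $\pm w_0$, we can require that
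\begin{itemize}
\item[(i)] no cone contains rays from two of the sets $F^j{\rm St}_\pm$ with different indices $(j,\pm)$;
\item[(ii)] $\pm y_1>0$, away from the origin, on every cone containing a ray of ${\rm St}_\pm$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a finite union $\mathcal T$ of rational cones whose set of directions lies between $\{\varrho\ge c_1^{2/3}\}$ and $\{\varrho\ge c_1^{1/3}\}$. By \eqref{lyap}, the closure of $\mathcal T\smallsetminus F\mathcal T$ is a rational polyhedral fundamental domain for $\mathcal U$. Its two boundary parts meet only at $0$. Subdivide it into rational cones so that the subdivisions of the two boundary parts correspond under $F$, and take all translates.

After equivariant barycentric subdivisions, the quotient by $F$ is a finite simplicial complex. We can then insert $\pm w_0$ and desingularize by equivariant star subdivisions. Finally, subdivide all the edges issuing from $\pm w_0$ and their translates, and repeat this many times. The rays at combinatorial distance at most two from $\pm w_0$ become arbitrarily close to $\pm w_0$. This gives (i) and (ii).
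\end{proof}

Let $X_\Sigma$ be the associated toric manifold. We write $D_v$ for the compact divisor attached to a ray with primitive generator $v$. Put $\Omega=X_\Sigma\smallsetminus\Log^{-1}(V_-)$.

\begin{lemma}
The set $\Omega$ is open, and $X_m=\Omega/\langle F^m\rangle$ is a compact complex manifold for every $m\ge1$.
\end{lemma}

\begin{proof}
Suppose that points $z_j\in T$ tend to a point in the orbit of a cone $\sigma\ne\{0\}$. Then $\Log z_j$ tends to infinity at bounded distance from $\sigma$, so its limit directions lie in $\mathcal U$. This shows that $\Omega$ is open. Conversely, suppose that $\Log z_j$ tends to a direction in $\mathcal U$. By local finiteness a subsequence lies in one cone, and so a subsequence of $(z_j)$ tends to a boundary point. Hence a subset of $T\cap\Omega$ is relatively compact in $\Omega$ if and only if $\log\varrho\circ\Log$ is bounded on it. By \eqref{lyap} and the density of $T\cap\Omega$, the action of $F$ is proper and cocompact. It is free because $\Z$ has no torsion.
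\end{proof}

Let $\mathsf D_\pm$ be the union of the $D_v$ with $v\in{\rm St}_\pm$. Let $Q_\pm\subset\Omega$ be the union of the following sets:
\begin{itemize}
\item the part of $T$ where $y_2\le0$ and $\pm y_1>0$;
\item the divisors $D_v$ with $y_2(v)\le0$ and $\pm y_1(v)>0$;
\item the translates $F^j\mathsf D_\pm$, $j\in\Z$.
\end{itemize}
The next lemma is the reason for our choice of $\Omega$.

\begin{lemma}\label{conv}
The sets $Q_+$ and $Q_-$ are closed, disjoint, and invariant under $K$ and $F$. Every point outside $Q_+\cup Q_-$ has a neighborhood on which $|z^{A^jb_i}|\le\exp(-\delta\lambda_2^j)$ for some $\delta>0$, all $i$ and all large $j$.
\end{lemma}

\begin{proof}
For $\sigma\in\Sigma$, the set $(\sigma\smallsetminus\{0\})\cap\{y_2\le0\}$ is convex and does not meet $V_-$. So $y_1$ has a constant sign on it. If this set is nonempty, it contains a ray of $\sigma$. These two facts, the description of limits in the preceding proof, and Lemma~\ref{fan} give the first assertion.

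A point outside $Q_+\cup Q_-$ either lies in $T$ and has $y_2>0$, or lies in the orbit of a cone on whose rays $y_2>0$. In both cases $y_2\ge\delta_0(1+\|y\|)$ on the torus points nearby, for some $\delta_0>0$. The estimate follows from $\langle A^jb_i,y\rangle\ge\lambda_2^jy_2-C\mu^j\|y\|$.
\end{proof}

By Lemma~\ref{fan} (i), the set $\mathsf D_+$ embeds in $X_1$. We can therefore choose a continuous $K$-invariant function $\theta:\Omega\to\R$ such that $\theta\circ F=\theta+1$ and $\theta=0$ on $\mathsf D_+$. We cover $\Omega$ by the open sets
$$U_j=\{|\theta+j|<2/3\}\smallsetminus Q_-\quad(j\in\Z),\qquad U_\infty=\Omega\smallsetminus Q_+.$$
We have $U_j=F^{-j}U_0$, and no intersection of two of these sets meets a translate of $\mathsf D_\pm$.

The set $U_0$ is relatively compact, so it meets only finitely many $D_v$. Those that meet $U_0\cap U_\infty$ satisfy $y_2(v)>0$. Hence there is a common bound $\kappa$ for the pole orders of the $z^{b_i}$ on $U_0$ and of the $z^{A^jb_i}$, $j\ge0$, on $U_0\cap U_\infty$. Let $D$ be $\kappa$ times the sum of the $D_v$ that do not belong to a translate of $\mathsf D_\pm$. This divisor is $F$-invariant and is disjoint from $D_{\pm w_0}$.

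\medskip
We now turn to cohomology. The quotient $\widetilde\Delta=\Omega/K$ is a manifold with corners whose interior is $V\smallsetminus V_-$, so it is contractible. Let $\pi:X_m\to\Delta=\widetilde\Delta/\langle F^m\rangle$ be the projection. Its fibers have bases of Stein Reinhardt neighborhoods. So $H^p(X_m,\mathcal V)=H^p(\Delta,\pi_*\mathcal V)$ for every vector bundle $\mathcal V$.

Let $\mathcal V$ be one of the bundles $\cO(lD)$, $0\le l\le r$, or the logarithmic tangent bundle, which is $\cO\otimes M^*$ on $\Omega$. The local sections of $\pi_*\mathcal V$ are absolutely convergent Laurent series. If $S\subset M$ is $A^m$-invariant, the series with exponents in $S$ form a direct summand $\mathcal V_S$ of $\pi_*\mathcal V$.

\begin{lemma}\label{modes}
There is a finite set $S_0\subset M$, independent of $m$, such that $H^*(\Delta,\mathcal V_S)=0$ whenever $S$ is disjoint from $A^\Z S_0$.
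\end{lemma}

\begin{proof}
Choose hermitian metrics on $\Omega$ and $\mathcal V$ that are invariant under $K$ and $F$. The projection onto the Fourier modes in $S$, for the action of $K$, is defined on smooth forms on $X_m$ and commutes with $\dbar$ and $\dbar^*$. So $H^*(\Delta,\mathcal V_S)$ is the space of harmonic forms $\eta$ with modes in $S$. G\aa rding's inequality gives $\|\eta\|_1\le C\|\eta\|_0$, where $C$ does not depend on the covering $X_m\to X_1$.

Let $S_0$ be the set of lattice points of norm at most $R$. Every $F^{j*}\eta$ has only modes of norm larger than $R$. Apply Parseval's formula to these forms on a fixed $K$-invariant fundamental domain of $F$, and sum over $0\le j<m$. We get $R\|\eta\|_0\le C'\|\eta\|_1$, with $C'$ independent of $m$. It suffices to take $R>CC'$.
\end{proof}

\begin{lemma}\label{level}
There are integers $N\ge2$ and $0<\rho_1<\dots<\rho_r<m$ such that $m$ is admissible in Proposition~\ref{rec}, $A^m\equiv1\pmod N$, and the following holds. Put $a_i=A^{\rho_i}b_i$, and let $a\in A^\Z S_0$.
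\begin{itemize}
\item[(i)] If $a\equiv0\pmod N$, then $a=0$.
\item[(ii)] If $a\equiv a_i\pmod N$, then $a\in A^{m\Z}a_i$.
\item[(iii)] If $k-i\ge2$, then $a\not\equiv a_{i+1}+\dots+a_k\pmod N$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\partial_i:M\to\Z$ be the derivative at $t=1$ of the component in the $i$-th copy of $\mathsf R$. Then $\partial_i(A^jb_l)$ equals $j$ if $l=i$, and $0$ otherwise. Let the integer $R$ bound all $|\partial_i|$ on $S_0$, and put $\rho_i=(2R+1)i$.

Choose $N_1$ such that reduction modulo $N_1$ is injective on the finite set formed by $0$, $S_0$ and the $A^jb_i$ with $|j|\le R$. Let $N>\max(m_0,2\rho_r)$ be a multiple of $q$, of $N_1$, and of the order of $A$ modulo $N_1$. Let $m$ be the order of $t$ in $\mathsf R/N\mathsf R$. The ring $\mathsf R$ maps onto $\Z[t]/(t-1)^2$ and onto $\mathfrak o$. So $N$ divides $m$, and $\lambda^m\equiv1$, $A^m\equiv1\pmod N$. Property (i) is clear.

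Write $a=A^ja^0$ with $a^0\in S_0$, and suppose that $a\equiv a_{i+1}+\dots+a_k\pmod N$. Then $\rho_l-j\equiv\partial_l(a^0)\pmod N$ for $i<l\le k$. This cannot hold for two consecutive values of $l$, which proves (iii). In case (ii), put $j'=\partial_i(a^0)$. We get $a^0\equiv A^{j'}b_i\pmod{N_1}$, and hence $a^0=A^{j'}b_i$. Thus $a=A^{j+j'}b_i$, and $a\equiv a_i\pmod N$ gives $j+j'\equiv\rho_i\pmod m$.
\end{proof}

From now on these integers are fixed and $X=X_m$. The $N$-torsion subgroup $T[N]$ commutes with $F^m$, so it acts on $X$. For $0\le i<k\le r$ we put
$$S_{ik}=A^{m\Z}a_{i+1}+\dots+A^{m\Z}a_k\subset M.$$
These sets satisfy $S_{ij}+S_{jk}=S_{ik}$.

\section{Obstructed rational curves: proof of Theorem~\ref{undec}}\label{sec-blow}

We shall use the following standard fact. Let $\beta:Y'\to Y$ be the blow-up of a submanifold $Z$ of codimension at least two. Then $\beta_*TY'=\ker(TY\to N_Z)$, and the higher direct images vanish. Hence there is an exact sequence
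\begin{multline}\label{blow}
0\to H^0(TY')\to H^0(TY)\to H^0(N_Z)\\
\to H^1(TY')\to H^1(TY)\to H^1(N_Z).
\end{multline}
The last map is the obstruction to extending $Z$ to a first order deformation of $Y$.

\subsection*{The fixed manifold}
Let $G=T[N]\times\Z/2$, where $\Z/2$ acts trivially on $X$. For $0\le i\le r$, put $L_i=\cO(-iD)$. We twist its natural action of $T[N]$ so that the invariant sections have exponents congruent to $-(a_1+\dots+a_i)$ modulo $N$, and we let $\Z/2$ act trivially. Let $L_{r+1}=\cO$, with $\Z/2$ acting by $-1$.

Let $Z_j$, $j\in\Z$, be the matrix indexed by $0,\dots,r$ whose $(i-1,i)$ entry is $z^{A^jb_i}$ if $j\equiv\rho_i\pmod m$ and $1\le i\le r-1$, and whose other entries vanish. Put
$$\Pi_j=(1+Z_j)(1+Z_{j+1})(1+Z_{j+2})\cdots.$$
By Lemma~\ref{conv} and the choice of $D$, the matrices $1+Z_j$ and $\Pi_j$ are $G$-invariant holomorphic automorphisms of $L_0\oplus\dots\oplus L_r$ over $U_j\cap U_{j+1}$ and $U_j\cap U_\infty$ respectively. We glue copies of this direct sum by the rules
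\begin{equation}\label{glue}
s_j=(1+Z_j)s_{j+1},\qquad s_j=\Pi_js_\infty.
\end{equation}
These rules form a cocycle that is invariant under $F^m$. They define a $G$-bundle $E$ on $X$, with subbundles $E_i$ spanned by $L_0,\dots,L_i$. Since the index $i=r$ was omitted from $Z_j$, we have $E=E_{r-1}\oplus L_r$.

In the bundle of lines $\PP(E\oplus L_{r+1})$, blow up $\PP(E_0)$ and then, successively, the strict transforms of $\PP(E_1),\dots,\PP(E_{r-1})$. Call the result $P\to X$. The section $\PP(L_r)$ is disjoint from these centers.

Let $\Theta$ be the sheaf on $\Delta$ of $G$-invariant holomorphic vector fields on $P$. Put $\mathcal L_{ik}=\cO((k-i)D)_{S_{ik}}$. In the frames \eqref{glue}, consider the operators
$$\partial_\xi+\delta+\mathsf n,$$
where $\xi\in M^*\otimes\C$ is a constant toric vector field, $\delta$ is a constant diagonal matrix, and $\mathsf n$ is strictly upper triangular with $(i,k)$ entry in $\mathcal L_{ik}$. This class of operators is stable under brackets and under the changes of frame. It defines a sheaf of Lie algebras $\mathfrak L\subset\Theta$. We write $\mathfrak a$ for its abelian quotient, the local system of pairs $(\xi,\delta)$.

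\begin{lemma}\label{cohom}
The natural map $H^*(\Delta,\mathfrak L)\to H^*(P,TP)^G$ is an isomorphism. Moreover $H^*(\Delta,\mathcal L_{ik})=0$ for $k-i\ge2$.
\end{lemma}

\begin{proof}
In a fiber of $P\to X$, each successive center is rational and has trivial normal bundle. The sections of this normal bundle come from linear maps preserving the earlier members of the flag. By \eqref{blow} and its continuation, the tangent bundle of the fiber has no higher cohomology, and its sections are the endomorphisms preserving the flag, modulo scalars. Therefore $H^*(P,TP)^G=H^*(\Delta,\Theta)$.

Invariance under $\Z/2$ removes the entries between $L_{r+1}$ and $E$. A vector field on $X$ that is invariant under $T[N]$ is tangent to each $D_v$, because $D_v$ is a component of the fixed locus of $v(\mu_N)$, where $\mu_N$ is the group of $N$-th roots of unity. So $\Theta$ has a filtration whose graded pieces are the invariant sections of the following bundles: the logarithmic tangent bundle, $r+1$ copies of $\cO$, and the $\Hom(L_k,L_i)$ with $i<k\le r$. The corresponding pieces of $\mathfrak L$ are the direct summands with exponents in $\{0\}$, $\{0\}$ and $S_{ik}$ respectively. Both assertions now follow from Lemmas~\ref{modes} and~\ref{level}.
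\end{proof}

Let $\mathsf A$ be an Artin local $\C$-algebra with maximal ideal $\mathfrak m$. A torsor on $\Delta$ under $\exp(\mathfrak L\otimes\mathfrak m)$ defines, by regluing, a $G$-equivariant deformation of $P$ over $\mathsf A$. We call it an \emph{$\mathfrak L$-deformation}.

\begin{lemma}\label{unobs}
The $\mathfrak L$-deformations are unobstructed. Hence there is a formal $\mathfrak L$-deformation over a power series ring whose Kodaira--Spencer map is an isomorphism onto $H^1(P,TP)^G$.
\end{lemma}

\begin{proof}
Let $\mathsf A'\to\mathsf A$ be a small extension, and let $\mathfrak n'\subset\mathfrak L$ be the ideal formed by the entries with $k-i\ge2$. By Lemma~\ref{cohom}, the obstruction space $H^2(\mathfrak L)$ injects into $H^2(\mathfrak L/\mathfrak n')$. So we may work modulo $\mathfrak n'$.

A deformation then consists of a class in $H^1(\mathfrak a)\otimes\mathfrak m$ and of the superdiagonal entries of the deformed transition matrices. For each $i$, these entries form a cocycle with values in $\mathcal L_{i-1,i}\otimes\mathsf A$, twisted by that class. Lift the class to $\mathsf A'$. Since $\widetilde\Delta$ is contractible, the twist amounts to composing $F^{m*}$ with a map
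$$z^a\mapsto\exp(\langle a,\xi\rangle+\delta_i)\,z^a,$$
where $\xi$ and $\delta_i$ have coefficients in the maximal ideal.

The orbit $S_{i-1,i}$ is free. We can thus define $\chi(a)\in\mathsf A'$ on it by $\chi(a_i)=1$ and $\chi(A^ma)=\exp(\langle A^ma,\xi\rangle+\delta_i)\chi(a)$. Since $\|A^jb_i\|$ is comparable to $\lambda_2^{|j|}$, we have $\log\chi(a)=O(\|a\|)$. By nilpotence, $\chi^{\pm1}$ has polynomial growth. So $z^a\mapsto\chi(a)z^a$ preserves the convergence of Laurent series on Reinhardt domains, and it identifies the twisted sheaf with $\mathcal L_{i-1,i}\otimes\mathsf A'$. The cocycles therefore lift.
\end{proof}

By Serre's construction \cite{Se}, there is a smooth complete intersection $B$ over $\overline\Q$, of any prescribed dimension at least $4$, on which $G$ acts freely. We take it of high degree. The Euler and normal sequences, and the ampleness of the canonical bundle, give
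$$H^1(B,\cO)=H^0(B,TB)=H^2(B,TB)=0.$$
By the K\"unneth formula, the first order deformations of the manifold $(P\times B)/G$ form the space $H^1(P,TP)^G\oplus H^1(B,TB)^G$.

Choose finitely many computable points of $(P\times B)/G$ such that no nonzero holomorphic vector field vanishes at all of them. We take them over the torus part of $X$ and outside $\PP(L_r)$. Let $W$ be the blow-up of these points. Then $H^0(W,TW)=0$. We put
$$h=\dim H^1(W,TW)+\rank M-1.$$
The dimension of $W$ can be any integer $n\ge n_0:=\rank M+r+5$. Finally, fix $z_0\in T$ with positive rational coordinates such that $y_2(\Log z_0)>0$. Nothing so far depends on $e$.

\subsection*{The blow-ups}
Let $u_1,\dots,u_r$ be the sequences attached to $e$ by Proposition~\ref{rec}. The element $t^m$ generates the algebra $\mathsf R\otimes\Q$, and its minimal polynomial is $\prod_{|k|\le2q}(x-\Lambda^k)^{d+1}$. So there is a linear form on $\mathsf R\otimes\Q$ taking the value $u_i(\nu)$ at $t^{\rho_i+m\nu}$ for all $\nu$. Multiply all the $u_i$ by a common positive denominator. We obtain $w''\in M^*$, vanishing on $\mathfrak o\oplus\mathfrak o$, such that $w=pw_0+w''$ satisfies
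\begin{equation}\label{weights}
\langle A^{m\nu}a_i,w\rangle=u_i(\nu),\qquad y_2(w)=0,
\end{equation}
for every integer $p$. Choose a prime $p$ so large that $w$ is primitive and $\pm w$ lies in the open star of $\pm w_0$.

Blow up the stratum of the cone whose relative interior contains $w$, and repeat until $w$ spans a ray. This process terminates, because the sum of the coordinates of $w$ in that cone decreases. Do the same for $-w$. We obtain $X'\to X$, with all centers lying over $D_{\pm w_0}$. Let $P'$ be the blow-up of $P\times_XX'$ along the restrictions of the section $\PP(L_r)$ to $D_w$ and $D_{-w}$.

None of these centers has invariant cohomology in its normal bundle. For a toric stratum, the normal bundle is a sum of bundles $\cO(D_v)$, and $v(\mu_N)$ fixes the stratum while acting nontrivially on $\cO(D_v)$. Pulling back to $P$ does not change the cohomology. For the last two centers, the additional summands are the $\Hom(L_r,L_i)$ with $i\ne r$. These are trivial bundles on the complete toric manifolds $D_{\pm w}$, twisted by nontrivial characters of $G$.

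Let $W'$ be the blow-up of $(P'\times B)/G$ at the points chosen above. It is an iterated blow-up of $W$, and \eqref{blow} gives
$$H^0(W',TW')=0,\qquad H^1(W',TW')\simeq H^1(W,TW).$$

The map $t\mapsto z_0\,w(t)$ extends to an embedding of $\PP^1$ in $X'$. Indeed, $y_2$ is a positive constant on its torus part, so this part lies in $\Omega$ and is disjoint from its translates by powers of $F$. The curve meets the boundary only at $t=0$ and $t=\infty$, where it crosses $D_w$ and $D_{-w}$ transversally. Lift it to the section $\PP(L_r)$, and let $C\subset P'$ be the strict transform. Its translates by $G$ are equal or disjoint, and its stabilizer is $G_C=w(\mu_N)\times\Z/2$. Its normal bundle is
\begin{equation}\label{normal}
N_C=\big(\cO\otimes(M^*\otimes\C)/\C w\big)\oplus\Hom(L_r,E_{r-1}\oplus L_{r+1})(-[0]-[\infty]).
\end{equation}
All the $L_i$ are trivial on $C$, so the second summand has no nonzero section.

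We define $Y_e$ to be the blow-up of $W'$ along $(C\times B)/G_C$. By \eqref{blow}, we have $H^0(Y_e,TY_e)=0$ and an exact sequence
\begin{equation}\label{final}
0\to(M^*\otimes\C)/\C w\to H^1(Y_e,TY_e)\to H^1(W',TW')\xrightarrow{\ \rm ob\ }H^1(C,N_C)^{G_C}.
\end{equation}
Thus $\dim H^1(Y_e,TY_e)=h-\rank({\rm ob})$.

The manifolds $Y_e$ are computably presented, uniformly in $e$. The transition maps of $W$ are built from maps that are algebraic over $\overline\Q$ and from the entries of the $\Pi_j$, whose convergence is effective by Lemma~\ref{conv}. The choice of a finite atlas and of the constants involved is a fixed finite amount of information. The vector $w$ and the sequence of toric blow-ups are computed from $e$. Every center is then given in the charts by explicit algebraic equations over $\overline\Q$. The implicit function theorem provides computable coordinates adapted to a center, and the usual charts of the blow-up are monomial in these coordinates.

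\subsection*{The case $e\in\cS$}
Let $\epsilon^2=0$. Insert in $Z_j$ the additional $(r-1,r)$ entry $\epsilon z^{A^jb_r}$ whenever $j\equiv\rho_r\pmod m$. This gives an equivariant first order deformation of $E$ that is trivial near $\mathsf D_\pm$. It induces a deformation of $W'$. We show that $C$ does not extend to it.

The torus part of the curve does not meet $Q_\pm$. So the frame of $U_\infty$ is defined on $\PP^1\smallsetminus\{0\}$. The point $0$ lies in $U_0$. The frame of $U_0$ extends to $\PP^1\smallsetminus\{\infty\}$, because the matrices $1+Z_j$ are holomorphic and invertible on $T$. The transition matrix between the two frames is $\Pi_0(z_0w(t))$. For $i<k$, its $(i,k)$ entry is $f_{ik}(t)$ if $k<r$ and $\epsilon f_{ir}(t)$ if $k=r$, where
$$f_{ik}(t)=\sum_{0\le\nu_{i+1}\le\dots\le\nu_k}\ \prod_{l=i+1}^k z_0^{A^{m\nu_l}a_l}\,t^{u_l(\nu_l)}.$$
Here we used \eqref{weights} and the inequalities $0<\rho_1<\dots<\rho_r<m$.

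By \eqref{normal}, an extension of $C$ would give entire functions $\sigma_i^+$ of $t$ and $\sigma_i^-$ of $1/t$, without constant terms, such that
$$\sigma_i^+=\sigma_i^-+\sum_{i<k<r}f_{ik}\,\sigma_k^-+f_{ir},\qquad0\le i<r.$$
By Proposition~\ref{rec} (a), the series $f_{ir}$ has only positive exponents when $i\ge1$. Descending induction gives $\sigma_i^-=0$ for $i\ge1$. The equation for $i=0$ becomes $\sigma_0^+-\sigma_0^-=f_{0r}$, so the constant term of $f_{0r}$ must vanish. However, this constant term is a sum of positive numbers, and the sum is nonempty by Proposition~\ref{rec} (c). Hence ${\rm ob}\ne0$. This proves Theorem~\ref{undec} (ii).

\subsection*{The case $e\notin\cS$}
By \eqref{weights} and Proposition~\ref{rec} (a) and (b), we have
\begin{equation}\label{nozero}
0\notin\langle S_{ir},w\rangle\qquad\hbox{for }0\le i<r.
\end{equation}
The sections of $\mathfrak L$ project to toric vector fields, so they lift to $P\times_XX'$. The sections of $\mathcal L_{ir}$ are holomorphic along $D_{\pm w}$, and they vanish there by \eqref{nozero}. So $\mathfrak L$ is tangent to the last two centers and lifts to $P'$. The formal deformation of Lemma~\ref{unobs} therefore induces one of $P'$.

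We show that $C$ extends to this deformation. Pull the deformation back to $\widetilde\Delta$, where its $\mathfrak a$-part can be trivialized. The base is then undeformed. The bundle is given, on a covering by $K$-invariant open sets, by unipotent matrices $g_{\alpha\beta}$ whose $(i,k)$ entries are formal series with coefficients in $\mathcal L_{ik}$.

Adjoin further formal parameters $\xi\in M^*\otimes\C$, and restrict the bundle to the curve $t\mapsto z_0\exp(\xi)w(t)$. We get a covering of $\PP^1$ by rotation invariant open sets, on which $g^{ik}_{\alpha\beta}$ is a Laurent series in $t$ with exponents in $\langle S_{ik},w\rangle$. We look for a global section with local components $(\sigma^0_\alpha,\dots,\sigma^{r}_\alpha)$, where $\sigma^r_\alpha=1$ and, for $i<r$, the series $\sigma^i_\alpha$ has exponents in $\langle S_{ir},w\rangle$. The equations are
$$\sigma^i_\alpha-\sigma^i_\beta=\sum_{k>i}g^{ik}_{\alpha\beta}\,\sigma^k_\beta.$$
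Suppose that the components of index larger than $i$ have been found. The right hand side is then a cocycle with exponents in $\langle S_{ir},w\rangle$. The cohomology of $\cO_{\PP^1}$ consists of the constants only. By \eqref{nozero}, the direct summand with these exponents has neither $H^0$ nor $H^1$. So $\sigma^i$ exists and is unique, to every order.

The section obtained in this way is invariant under $G_C$, by uniqueness. Its components $\sigma^i$ with $i<r$ vanish at $0$ and $\infty$, so it lifts to the deformation of $P'$. This is the required extension of $C$.

Now take the product with a complete equivariant deformation of $B$, which is unobstructed because $H^2(B,TB)=0$. Let the blown-up points move freely, and blow up the deformed center $(C\times B)/G_C$. We obtain a formal deformation of $Y_e$ over a power series ring. In \eqref{final}, the parameters $\xi$ span the kernel $(M^*\otimes\C)/\C w$, and the other parameters map onto $H^1(W',TW')$. Hence ${\rm ob}=0$, and the Kodaira--Spencer map onto $H^1(Y_e,TY_e)$ is surjective. It follows that the completed local ring of the Kuranishi space is a power series ring in $h$ variables. This proves Theorem~\ref{undec} (i), and completes the proof of Theorem~\ref{main}.\qed

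\section{Consequences and further questions}\label{sec-final}

Demailly and Gaussier restate Bogomolov's question as the surjectivity of a functor from foliated algebraic varieties to compact complex manifolds \cite[Question 7.1]{DG}. We did not assume $Z$ projective, so Theorem~\ref{main} answers this version negatively as well. In particular, the distributions in their embedding theorem for integrable structures \cite[Theorem 1.6]{DG} cannot in general be replaced by foliations, whatever the dimension of the ambient variety.

The proof does not identify a value of $e$ that gives a counterexample, and the integer $n_0$ is very large. It does show that there are infinitely many such values of $e$, since finitely many exceptions could be built into the algorithm. Two natural questions are left open.

\begin{question}
Is every compact K\"ahler manifold embeddable? Is every compact complex surface embeddable?
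\end{question}

\begin{question}
Are the embeddable structures dense in every Kuranishi space?
\end{question}

By \cite[Prop.~1.7]{DG}, density would follow from an approximation theorem for holomorphic foliations by Nash algebraic ones. Theorem~\ref{main} does not exclude it, since a set of measure zero can be dense.

\end{document}
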